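\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\qed}{\qquad $\Box$}
\newcommand{\sect}[1]{\medskip\noindent{\bf #1}}
\newcommand{\step}[1]{\smallskip\noindent{\it #1}}

\title{The Chisini Problem for Fibrations over the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

This paper carries Chisini's uniqueness problem over from coverings of the
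plane to families of varieties parametrized by the plane. For families of
curves the answer is as follows.

\begin{thm}\label{main}
For every $g\ge2$ there is a number $C(g)$ such that no curve
$B\subset\PP^2$, whatever its degree, is the discriminant of more than $C(g)$
non-equivalent generic fibrations $X\to\PP^2$ of genus~$g$.
\end{thm}

Section~1 contains the definitions, a version for fibres of any dimension
(Theorem~\ref{vanish}), and an example showing that $C(g)$ can be
exponentially large. Section~2 reduces Theorem~\ref{vanish} to a bound for the
cohomology of $\pi_1(\PP^2\setminus B)$ with finite coefficients, which is
obtained in sections~3 and~4. Theorem~\ref{main} is proved in section~5.

\sect{1. Generic morphisms and the Chisini problem.}
Let $X$ be a non-singular irreducible complex projective variety of dimension
$m+2$, $m\ge0$. We call a morphism $f:X\to\PP^2$ with critical locus $R$
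{\it generic\/} if
\begin{itemize}
\item[i)] near each point of $R$, in suitable coordinates, $f$ sends
 $(u,z_0,\dots,z_m)$ to
 $$(u,\ z_0^2+z_1^2+\dots+z_m^2)\quad\mbox{or}\quad
   (u,\ z_0^3+uz_0+z_1^2+\dots+z_m^2),$$
 and the second form occurs at least once;
\item[ii)] the {\it discriminant\/} $B=f(R)$ is irreducible and its
 singularities are ordinary nodes and cusps;
\item[iii)] $R\to B$ is the normalization.
\end{itemize}
For $m=0$ these are the generic coverings of degree $\ge3$ of~\cite{Ku1,Ne}.
For $m>0$ the same local models appear in Auroux's work~\cite{Au}. A
{\it generic fibration of genus $g$\/} is a generic morphism whose general
fibre is a connected curve of genus~$g$. A general net in a sufficiently ample
linear system on a surface is an example. Two fibrations are {\it
equivalent\/} if their generic fibres are isomorphic over $\CC(\PP^2)$.

Chisini~\cite{Ch} conjectured that a generic covering of degree $\ge5$ is
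determined by~$B$. Kulikov~\cite{Ku1} derived a numerical criterion for this
from the Hodge index theorem. Nemirovski~\cite{Ne} used the
Bogomolov--Miyaoka--Yau inequality to make the criterion independent of the
curve, and so proved the conjecture in degree $\ge12$. Kulikov then treated
linear projections~\cite{Ku2} and extended both results to coverings
of~$\PP^k$~\cite{Ku3}. In any degree, Catanese~\cite{Ca} bounded the number of
coverings by an exponential function of the genus and the number of cusps
of~$B$.

For $m=1$ the question belongs to the circle of the Shafarevich conjecture.
The number of non-isotrivial families with a given discriminant is finite by
the theorem of Parshin~\cite{Pa} and Arakelov~\cite{Ar}. Caporaso~\cite{Cap}
bounded it in terms of $g$ and $\deg B$, and Heier~\cite{He} gave effective
bounds over a curve. For arbitrary families the dependence on $\deg B$ cannot
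be removed, as the quadratic twists of a hyperelliptic family along the
components of a reducible discriminant show. Theorem~\ref{main} removes it for
generic fibrations.

One cannot hope for uniqueness. Let $C$ be a general plane curve of even
degree $N\ge4$, and let $Q_0,Q_1,Q_2$ be general ternary quadratic forms. Each
square root $\theta$ of ${\mathcal O}_C(1)$ defines a double covering
$X_\theta$ of $C\times\PP^2$ branched along $\{\sum x_iQ_i(u)=0\}$. The
projection $X_\theta\to\PP^2$ is a generic fibration of genus
$g=(N-1)(N-2)+N/2-1$. Its discriminant is the preimage of the dual curve of
$C$ under $(Q_0:Q_1:Q_2)$ and does not depend on~$\theta$. The map
$X_\theta\to C$ is the Albanese map and $C$ has no automorphisms, so the
equivalence class of the fibration determines~$\theta$. Hence
$C(g)\ge2^{(N-1)(N-2)}\ge 2^{g-\sqrt g}$ for these~$g$.

For arbitrary $m$, let $\Lambda\subset H_m(\mbox{fibre},\QQ)$ be the lattice
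generated by the vanishing cycles. We call the local system
$V=\Lambda\otimes\QQ$ on $\PP^2\setminus B$ the {\it vanishing system\/}
of~$f$.

\begin{thm}\label{vanish}
For every $r$ there is an effective constant $C'(r)$ with the following
property. If $B$ is the discriminant of a generic morphism whose vanishing
system has rank $\le r$, then the generic morphisms of all dimensions with
discriminant $B$ have at most $C'(r)$ non-isomorphic vanishing systems.
\end{thm}

For $m=0$ the proof also gives Chisini's statement in degree $\ge5$, and an
absolute bound in degrees $3$ and~$4$ (Corollary~\ref{finite}).

Throughout, $d$ is the degree of $B$, $d^*$ is its class, and $n$ and $c$ are
the numbers of its nodes and cusps, so that
\begin{equation}\label{pl}
d^2=d+d^*+2n+3c .
\end{equation}
We put $\pi=\pi_1(\PP^2\setminus B)$. This group is generated by the meridians
of $B$, which are all conjugate. The letter $\gamma$ denotes a meridian.

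\sect{2. Vanishing cycles modulo two.}
A meridian acts by the Picard--Lefschetz formula
$\gamma x=x\pm\langle x,\delta\rangle\delta$, and the vanishing cycles
$\delta$ are conjugate up to sign. At a cusp two of them satisfy
$\langle\delta,\delta'\rangle=\pm1$. Hence $\delta$ is primitive in $\Lambda$
and $(\gamma-1)\Lambda=\ZZ\delta$.

Over any field, a submodule that is not orthogonal to all vanishing cycles
contains all of them. The monodromy on the rational homology of the fibre is
semisimple~\cite[4.2.6]{De}. It follows that the form on $V$ is non-degenerate
and that $V$ is absolutely irreducible. Likewise, every proper submodule of
$\Lambda/2$ lies in the radical of the form. The radical is a trivial module
and does not contain~$\delta$. Thus
$$M=(\Lambda/2)/\mbox{radical}$$
is an irreducible $\FF_2[\pi]$-module on which $\gamma-1$ has rank one. The
two meridians at a cusp do not commute on~$M$.

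The lines $(\gamma-1)V$ form a local system $\chi$ of rank one, with monodromy
$\pm1$, on a punctured tubular neighbourhood of the smooth part of~$B$. It
plays the role of the two-torsion datum in Catanese's description of
coverings~\cite{Ca}.

\begin{prop}\label{mod2}
Let $f_1$ and $f_2$ be generic morphisms, possibly of different dimensions,
with the same discriminant. Then $M_1\cong M_2$. If $\chi_1\cong\chi_2$, then
$V_1\cong V_2$.
\end{prop}

\noindent{\it Proof.}
Let $k=\FF_2$, $L_i=M_i$ in the first case and $k=\QQ$, $L_i=V_i$ in the
second. The intersection complexes $F_i=\IC(L_i)$ are simple perverse sheaves
on $\PP^2$, so it is enough to find a non-zero morphism $F_1\to F_2$.

Let $\cN\subset T^*\PP^2$ be the conormal variety of $B$ with the zero section
removed. It is a connected Lagrangian submanifold, namely a $\CC^*$-bundle
over~$R$. By the local models and~\cite[5.4.4]{KS}, the microsupport of
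$Rf_{i*}k$ lies in the union of $\cN$ and the zero section. The same holds for
the simple constituents of its perverse cohomology sheaves, since vanishing
cycle functors are exact for the perverse $t$-structure. The sheaf $F_i$ is
such a constituent, because $L_i$ is a subquotient of the cohomology of the
fibre.

Off the zero section, the complex $\mu hom(F_1,F_2)$ is therefore supported on
$\cN$ and locally constant there~\cite[6.4.3]{KS}. Over the smooth part of $B$
it is the sheaf of homomorphisms between the vanishing cycles,
$\Hom((\gamma-1)L_1,(\gamma-1)L_2)$, placed in degree zero. This local system
of rank one is trivial: in the first case because $\FF_2^*=1$, and in the
second by assumption. Hence $H^0(\cN,\mu hom(F_1,F_2))=k$. Sato's
triangle~\cite[4.4.2]{KS} gives an exact sequence
$$\Hom(F_1,F_2)\to H^0(\cN,\mu hom(F_1,F_2))\to H^{-3}(\Delta,K|_\Delta),$$
where $K=\IC(L_1^*)\boxtimes\IC(L_2)$ and $\Delta\subset\PP^2\times\PP^2$ is
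the diagonal.

We show that the last group vanishes, using Deligne's join
construction~\cite{FL}. The modules $L_1^*$ and $L_2$ have no invariants, so
the cohomology of each factor of $K$ vanishes in degrees $\le-2$. Thus
$H^j(\PP^2\times\PP^2,K)=0$ for $j\le-3$. Let
$$\Omega=\{(v:v')\in\PP^5\mid v,v'\in\CC^3\setminus0\},$$
and let $p:\Omega\to\PP^2\times\PP^2$ be the natural $\CC^*$-bundle. By the
Gysin sequence, $H^{-3}(\Omega,p^*K)=0$. The sheaf $p^*K[1]$ is perverse, so
its derived direct image $\widetilde K$ on $\PP^5$ lies in ${}^pD^{\ge0}$. The
plane $\Pi=\{v=v'\}\subset\Omega$ maps isomorphically onto~$\Delta$, and
$\PP^5\setminus\Pi$ is a union of three affine open sets. Artin's
theorem~\cite[4.1]{BBD} and the Mayer--Vietoris sequence give
$H^j_c(\PP^5\setminus\Pi,\widetilde K)=0$ for $j<-2$. Hence
$H^{-4}(\PP^5,\widetilde K)=0$ surjects onto
$H^{-4}(\Pi,\widetilde K)=H^{-3}(\Delta,K|_\Delta)$.\qed

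\sect{3. An index inequality with finite coefficients.}
It remains to count the possible $\chi$. They can be read off from
$\Lambda/4$, so we have to control deformations of modules over $\FF_2$. Our
substitute for the Hodge index theorem is the following inequality. It is
modelled on the Bogomolov--Gieseker inequality for filtered complex local
systems~\cite{Mo}.

\begin{prop}\label{index}
Let $k$ be a finite field and $W$ a $k[\pi]$-module of dimension~$\rho$.
Suppose that $(\gamma-1)W$ has dimension $w>0$ and meets every proper
submodule in zero. Let $n_0$ be the number of nodes whose two meridians
satisfy $(\gamma-1)W=(\gamma'-1)W$. Then
\begin{equation}\label{ineq}
\rho\,(d+d^*+2n_0)\le w\,d^2 .
\end{equation}
\end{prop}

The proof uses maps to buildings. For Riemannian targets the next lemma is due
to Toledo~\cite{To}. We deduce it from the regularity theory of Gromov and
Schoen~\cite{GS}.

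\begin{lem}\label{psh}
Let $\{C_t\}$ be a holomorphic family of compact Riemann surfaces over a disc,
and let $\pi_1(C_t)$ act by automorphisms on a locally finite Euclidean
building. The infimum $E(t)$ of the energies of equivariant Lipschitz maps
from the universal covering of $C_t$ to the building is a continuous
subharmonic function of~$t$.
\end{lem}

\noindent{\it Proof.}
Nearby fibres are quasiconformally close, so $E$ is continuous. Work over a
small closed disc, and choose a K\"ahler form $\omega$ on the total space. For
an equivariant map $u$ on the total space, let $\theta_u\ge0$ be the
$(1,1)$-form given by the Hermitian part of the pulled-back metric. Scale it
so that $e_u(t)=\int_{C_t}\theta_u$ is the energy on $C_t$. Let $dA$ be the
area form of the disc. Up to a constant factor, the energy of $u$ for the
K\"ahler form $\omega+\lambda\,dA$ is
$$\int\theta_u\wedge\omega+\lambda\int e_u\,dA .$$

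Given $\varepsilon>0$, there is a Lipschitz equivariant map $v$ with
$e_v<E+\varepsilon$. Indeed, such maps exist locally in $t$, and they can be
patched by geodesic interpolation with weights depending only on $t$, since
energy is convex. Let $u$ minimize the energy for $\omega+\lambda\,dA$ with
the boundary values of~$v$. It exists and is locally Lipschitz in the
interior~\cite[\S2]{KoS}. We have $e_u\ge E$ and
$\int e_u\,dA\le\int e_v\,dA+\lambda^{-1}\int\theta_v\wedge\omega$. So $E$ is
an $L^1$-limit of such functions $e_u$, and it suffices to show that
$\ddb\theta_u\ge0$ as a current.

By~\cite[Theorem 6.4]{GS}, outside a closed set of Hausdorff codimension at
least two, $u$ maps locally into an apartment. Moreover, on each compact
subdomain there are Lipschitz functions $0\le\psi_j\le1$ which vanish near
this set, tend to $1$ off it, and satisfy
$\int|\nabla\nabla u|\,|\nabla\psi_j|\to0$. On the regular set $u$ is locally
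a tuple of harmonic functions $u_l$. The forms $\ddb u_l$ are primitive, so
$$\ddb\Bigl(\sum i\partial u_l\wedge\bar\partial u_l\Bigr)
=-\sum(\ddb u_l)^2\ge0 .$$
Let $\varphi\ge0$ be a test function. Multiply Bochner's inequality
$\Delta|\nabla u|^2\ge2|\nabla\nabla u|^2-C|\nabla u|^2$ by $\psi_j\varphi^2$
and integrate by parts. This shows that $\nabla\nabla u\in L^2_{\rm loc}$, and
hence that $\theta_u\in W^{1,2}_{\rm loc}$. Now integrate by parts once in
$\int\psi_j\varphi\,\ddb\theta_u\ge0$. The term containing $\nabla\psi_j$
tends to zero, and the other tends to $\int\ddb\varphi\wedge\theta_u$.\qed

\step{Proof of Proposition\/~\ref{index}.}
By (\ref{pl}) we may assume that $w<\rho$. Let $G$ be the image of $\pi$ in
$\GL(W)$.

\step{The building.}
Let $\cB$ be the Bruhat--Tits building of $\operatorname{SL}(W((\tau)))$, and
let $o$ be the vertex $W[[\tau]]$. It is the only point fixed by $\GL(W)$. A
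subspace $U\subset W$ defines a ray $s\mapsto se_U$ from $o$, passing through
the lattices $W[[\tau]]+\tau^{-s}U[[\tau]]$. The rays of any two flags lie in
a common apartment, where
$$\langle e_U,e_{U'}\rangle=\dim(U\cap U')-\dim U\dim U'/\rho .$$

Choose general affine coordinates $(t,x)$ on the plane. For $t$ outside a
finite set $\Sigma$, the vertical line over $t$ meets $B$ in distinct points
$x_1(t),\dots,x_d(t)$. Let $Y_t$ be the compact connected $G$-covering of this
line. Each point $y\in Y_t$ over one of the $x_i$ has a meridian
$\gamma_y\in G$. Put
$$W_y=(\gamma_y-1)W,\qquad e_y=e_{W_y},\qquad a=|e_y|^2=w-w^2/\rho>0 .$$
For $T>0$ and all $b\in\cB$ we claim that
\begin{equation}\label{ss}
\sum_y\dist(b,Te_y)\ge\sum_y\dist(o,Te_y).
\end{equation}
The left side is convex in $b$, and every direction at $o$ is a non-negative
combination of the $e_U$ in a flag. So we only need
$\sum_y\langle e_y,e_U\rangle\le0$ for all subspaces~$U$. This function of $U$
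is supermodular and $G$-invariant. The sum of all its maximizers is thus a
maximizer and a submodule, and on submodules the function is $\le0$ by
hypothesis.

\step{Closing up the curves.}
Fix a compact Riemann surface $Z$, a coordinate disc $\{|z|<2\}$ in it, and an
epimorphism $\pi_1(Z)\to\GL(W)$. Fix also a complement to every subspace
of~$W$. Let $T$ be a large integer and $\iota$ the order of $\gamma$ in~$G$.
Near $y$ take a coordinate $\zeta$ with $\zeta^\iota=x-x_i(t)$. Remove the disc
$|x-x_i(t)|<\exp(-T)$ around $y$, and attach a {\it tail\/}
$Z\setminus\{|z|<1\}$ by the rule $z\zeta=\exp(-T/\iota)$.

On the resulting closed curve we define a flat $\cB$-bundle. It is trivial on
the part coming from~$Y_t$. On the tail at $y$ it is given by the fixed
epimorphism, conjugated by the operator equal to $\tau^{-T}$ on $W_y$ and to
$1$ on its complement. The only point fixed by the monodromy of this tail
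is~$Te_y$.

Divide all energies by $2|G|$ times the area of the unit disc. Then a map that
runs along a geodesic of length $l$, linearly in $\log|x-x_i|$, on every
component of the preimage of an annulus $r_1<|x-x_i|<r_2$ has energy
$l^2/\log(r_2/r_1)$ there. Let $E_T(t)$ be the infimum of the energies of
sections, maximized over the finitely many choices of the
coordinates~$\zeta$. On any relatively compact open subset of
$\CC\setminus\Sigma$, this is a well-defined function for large~$T$. By
Lemma~\ref{psh} it is continuous and subharmonic.

\step{Lower bound.} For fixed $t$ we show that
\begin{equation}\label{low}
E_T(t)\ge daT-O(1)\qquad(T\to\infty).
\end{equation}
Cut the curve into a fixed connected core, the tails, and the necks over the
annuli $\exp(-T)<|x-x_i|<r_0$, where $r_0<1$ is small. Suppose that a section
has energy $E_0$ on the core and the tails together. By the Poincar\'e and
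trace inequalities, its values on the boundary of the core are within
$O(\sqrt{E_0})$ of one point $b$, in the $L^2$ sense. Apply the same
inequalities on the $\GL(W)$-covering of the tail at~$y$. They give a point
whose monodromy orbit has diameter $O(\sqrt{E_0})$, and the circumcentre of
this orbit is $Te_y$. So the values on the boundary of the tail are within
$O(\sqrt{E_0})$ of~$Te_y$. The constants do not depend on~$T$. By (\ref{ss})
and the Cauchy--Schwarz inequality, the energy on the necks is at least
$$d\bigl(T\sqrt a-O(\sqrt{E_0})\bigr)_+^2/T\ge daT-O(\sqrt{E_0}).$$
Adding $E_0$ gives (\ref{low}).

\step{Upper bounds.}
Below, $O(1)$ is independent of $t$ and $T$, and $o(1)\to0$ as $T\to\infty$,
locally uniformly in~$t$. Our test sections equal $Te_y$ on the tail at~$y$.

For large $|t|$, the mutual distances of the $x_i$ are comparable to $|t|$. We
can therefore use necks of logarithmic length $T+\log|t|+O(1)$. Going from $o$
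to $Te_y$ along them gives
\begin{equation}\label{inf}
E_T(t)-daT\le-da\log|t|+O(1)+o(1).
\end{equation}

As $t\to s\in\Sigma$, exactly two points $x_1,x_2$ collide. Put
$L=-\log|x_1-x_2|$. Then $L=-\frac j2\log|t-s|+O(1)$, where $j=1,2,3$ for a
vertical tangent, a node and a cusp respectively. For a component of the
preimage of the disc $|x-x_1|<r_0$, let $U$ be the sum of the $W_y$ over the
points $y$ in it. The stabilizer of the component is generated by two
meridians $\gamma,\gamma'$, so $U=(\gamma-1)W+(\gamma'-1)W$. Thus
$\sigma=\dim U\le2w$. Moreover, $\sigma=w$ for the $d^*$ tangents and for the
$n_0$ special nodes.

Put $\mu=2w/\sigma$. Over the annulus $2|x_1-x_2|<|x-x_1|<r_0$, go from $o$ to
$\mu Le_U$. Stay at this point down to the circles $|x-x_i|=|x_1-x_2|/2$,
$i=1,2$. Then follow the geodesics to the points~$Te_y$. Near the other $x_i$
go straight from $o$ to $Te_y$, and elsewhere stay at~$o$. The energy is
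$$(d-2)aT+\mu^2|e_U|^2L+\frac{2|Te_y-\mu Le_U|^2}{T-L-\log2}+O(1).$$
This equals $daT+(|\mu e_U-2e_y|^2-2a)L+O(1)+o(1)$, and
$|\mu e_U-2e_y|^2=4w-4w^2/\sigma$. Hence
\begin{equation}\label{fin}
E_T(t)-daT\le-\nu_s\log|t-s|+O(1)+o(1),
\end{equation}
where $\nu_s=j(w^2/\rho-w)$ if $\sigma=w$, and $\nu_s=jw^2/\rho$ otherwise.

\step{Conclusion.}
Suppose that $\sum\nu_s<da$, and choose $\nu_s'>\nu_s$ with $\sum\nu_s'<da$.
Apply the maximum principle to
$$E_T(t)-daT+\sum\nu'_s\log|t-s|$$
on a large disc with small discs around $\Sigma$ removed. Let $T\to\infty$,
and then let the domain exhaust $\CC\setminus\Sigma$. By (\ref{inf}) and
(\ref{fin}), the value at a fixed $t$ tends to $-\infty$ with $T$, contrary
to~(\ref{low}). Therefore $\sum\nu_s\ge da$. Since $\sum j=d(d-1)$, this reads
$$d(d-1)w^2/\rho-w(d^*+2n_0)\ge d(w-w^2/\rho),$$
which is (\ref{ineq}).\qed

\begin{cor}\label{h1}
For every finite-dimensional $k[\pi]$-module $N$,
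$$\dim H^1(\pi,N)\le\frac{d^2}{d+d^*}\,\dim N .$$
\end{cor}

\noindent{\it Proof.}
We may assume that $N$ is irreducible. If $N$ is trivial, the claim holds
because $H_1(\pi)$ is cyclic. Otherwise let $U\subset H^1(\pi,N)$ consist of
the classes that vanish on the subgroup $\langle\gamma\rangle$. Its
codimension is at most $\dim N$. The corresponding extension
$0\to N\to\widetilde N\to U\to0$ has no invariants and splits over
$\langle\gamma\rangle$. So every non-zero submodule of $\widetilde N$
contains~$N$. Dually, every proper submodule of $W=\widetilde N^*$ lies in
$U^*$, which meets $(\gamma-1)W$ in zero. Apply (\ref{ineq}) with
$\rho=\dim N+\dim U$ and $w\le\dim N$.\qed

\sect{4. Cusps and the class of the discriminant.}
We now eliminate the curve from the last estimate.

\begin{prop}\label{class}
Suppose that $\pi$ has a finite non-abelian quotient $G$ in which $\gamma$ has
$q$ conjugates. Then
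$$\frac{d^2}{24q^3}\le c\le6d\sqrt{d^*},\qquad\mbox{and hence}\qquad
\frac{d^2}{d^*}\le(144q^3)^2 .$$
\end{prop}

\noindent{\it Proof.}
For the lower bound we apply the Hodge index theorem on a covering, in the
spirit of~\cite{No,Ku1}. Let $Y\to\PP^2$ be the normal $G$-covering. For
$\gamma$ in the class of meridians of $G$, let $R_\gamma\subset Y$ be the
union of the ramification curves with meridian~$\gamma$. We use Mumford's
intersection numbers, rescaled so that
$\sum_{\gamma'}R_\gamma\cdot R_{\gamma'}=1$. By symmetry this sum does not
depend on~$\gamma$.

Put $\varepsilon=6c/d^2$. Blow up each cusp three times to get normal
crossings; this lowers $B^2$ by $6c$. On the corresponding normal covering,
the pull-back of $R_\gamma$ is $\widehat R_\gamma+Z_\gamma$, with
$\widehat R_\gamma$ the strict transform and $Z_\gamma$ effective and
exceptional. We have
$$R_\gamma\cdot R_{\gamma'}=\widehat R_\gamma\cdot\widehat R_{\gamma'}
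+\widehat R_\gamma\cdot Z_{\gamma'},\qquad
\widehat R_\gamma\cdot Z_{\gamma'}\ge0,\qquad
\sum_{\gamma'}\widehat R_\gamma\cdot Z_{\gamma'}=\varepsilon .$$
Distinct curves $\widehat R_\gamma$ and $\widehat R_{\gamma'}$ meet only over
the nodes, and only if $\gamma$ and $\gamma'$ commute. For fixed $\gamma$
these intersection numbers add up to at most $2n/d^2\le1$. Consequently
$$R_\gamma^2\ge-\varepsilon,\qquad\mbox{and}\qquad
R_\gamma\cdot R_{\gamma'}\le\varepsilon\ \mbox{ if }\
\gamma\gamma'\ne\gamma'\gamma .$$

All the $R_\gamma$ have the same degree. By the Hodge index theorem,
$(1/q-R_\gamma\cdot R_{\gamma'})$ is the Gram matrix of Euclidean vectors
$v_\gamma$ with sum zero. For a non-commuting pair we get
$|v_\gamma-v_{\gamma'}|^2\le4\varepsilon$ and
$\langle v_\gamma,v_{\gamma'}\rangle\ge1/q-\varepsilon$. The graph of
non-commuting pairs is connected: conjugation by a meridian preserves each of
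its components, while the meridians generate $G$ and are conjugate. So
$|v_\gamma|\le2(q-1)\sqrt\varepsilon$ for all~$\gamma$. It follows that
$1/q\le4q^2\varepsilon$, which is the lower bound.

For the upper bound we borrow the polynomial method of~\cite{ESZ}. By
(\ref{pl}) we may assume that $3\sqrt{d^*}<d$. In general affine coordinates
the slope $p=dx/dt$ is a function of degree $d^*$ on the normalization~$R$.
Put $\alpha=\lceil2\sqrt{d^*}\rceil<d$ and $\beta=\lceil4d/\alpha\rceil$.
Consider the polynomials of degree $\le\alpha$ in $(t,x)$ and $\le\beta$
in~$p$. Their restrictions to $R$ have poles bounded by a fixed divisor of
degree $\alpha d+\beta d^*$. They form a space of dimension greater than
$\alpha^2\beta/2+1\ge\alpha d+\beta d^*+1$, so some non-zero polynomial $\Phi$
in it vanishes on~$R$. Take one of least degree in~$p$. This degree is
positive because $\alpha<d$, and so $\partial\Phi/\partial p$ is not
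identically zero on~$R$. At a cusp $dt=dx=0$ and $dp\ne0$ on $R$, which forces
$\partial\Phi/\partial p=0$. Hence
$c\le\alpha d+\beta d^*\le6d\sqrt{d^*}$.\qed

\step{Proof of Theorem\/~\ref{vanish}.}
By Proposition~\ref{mod2}, all generic morphisms with discriminant $B$ have
the same module $M$, and $\dim M\le r$. The image of $\pi$ in $\GL(M)$ is
non-abelian. In it a meridian is determined by its vanishing cycle, so it has
fewer than $2^r$ conjugates. Proposition~\ref{class} gives
$$\frac{d^2}{d+d^*}\le\kappa:=(144\cdot8^r)^2 .$$

Let $\Lambda$ be the lattice of any of these morphisms.
Proposition~\ref{index} applies to $\Lambda/2$ with $w=1$, so $\Lambda$ has
rank at most~$\kappa$. The module $\Lambda/2$ is an extension of $M$ by a
trivial module $\FF_2^s$ with $s<\kappa$, and is determined by a class in
$H^1(\pi,\Hom(M,\FF_2^s))$. Its liftings to free $\ZZ/4$-modules form a torsor
under $H^1(\pi,\operatorname{End}(\Lambda/2))$. By Corollary~\ref{h1}, both
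groups have dimension at most $\kappa^3$. This leaves at most
$\kappa\cdot4^{\kappa^3}$ possibilities for the $\pi$-module $\Lambda/4$.

Finally, $(\gamma-1)(\Lambda/4)=(\ZZ/4)\delta$ and $\delta\ne-\delta$ in
$\Lambda/4$. So $\Lambda/4$ determines $\chi$, and by Proposition~\ref{mod2}
it determines~$V$.\qed

\begin{cor}\label{finite}
A plane curve is the branch curve of at most $2^{13}$ non-equivalent generic
coverings. If one of them has degree $\ge5$, there are no others.
\end{cor}

\noindent{\it Proof.}
For a covering of degree $N$, $\Lambda$ is the root lattice $A_{N-1}$. The
image of $\pi$ in $\GL(M)$ is $S_N$ if $N\ne4$, and $S_3$ if $N=4$. An
automorphism of $S_N$ that preserves transpositions is inner. So the second
assertion follows from Proposition~\ref{mod2}.

Coverings of degree $3$ and $4$ are given by liftings of $\pi\to\GL(M)=S_3$ to
$M\rtimes S_3=S_4$, that is, by classes in $H^1(\pi,M)$. These classes vanish
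on $\langle\gamma\rangle$. They all agree on the local group of each node,
where the two meridians go to disjoint transpositions. Let $U$ be the span of
their differences, and form $W$ from $U$ as in Corollary~\ref{h1}. Then
$n_0=n$, and (\ref{pl}) and (\ref{ineq}) give
$$(2+\dim U)(d^2-3c)\le d^2 .$$
The two cusp estimates in the proof of Theorem~1 of~\cite{Ne} imply that
$c<\frac53(d^2/2-c-n)$. Thus $c<5d^2/16$ and $\dim U\le13$.\qed

\sect{5. From vanishing cycles to curves.}
Here ``bounded'' means bounded in terms of~$g$. Besides the Torelli theorem we
use four results.
\begin{itemize}
\item[(a)] An abelian variety of dimension $\le g$ over $\CC(t)$ with zero
 trace has rational torsion points of bounded order only
 (Looper and Yap~\cite[Theorem 1.1]{LY}).
\item[(b)] Only finitely many non-isotrivial curves of genus $g$ over $\CC(t)$
 have good reduction outside a given finite set~\cite{Pa,Ar}.
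\item[(c)] Let a principally polarized abelian variety over a field be
 geometrically the Jacobian of a smooth curve. If the curve is hyperelliptic,
 the variety is a Jacobian over that field. Otherwise the only obstruction is
 a quadratic character~\cite{Se}. In families this character is an \'etale
 double covering, because the Torelli map of stacks is \'etale of degree two
 onto its image away from the hyperelliptic locus.
\item[(d)] If a hypersurface of degree $D$ in $\PP^l$ has multiplicity
 $\ge\mu$ at all points of a set, then this set lies on a hypersurface of
 degree $\le lD/\mu$ (Waldschmidt and Skoda, see~\cite{Wa}; the case of an
 infinite set follows from the finite case).
\end{itemize}

\step{Proof of Theorem\/~\ref{main}.}
Fix $B$ and a general line $\ell$. By Theorem~\ref{vanish} we may also fix the
vanishing system $V$. An isomorphism of vanishing systems can be scaled to
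preserve $\delta$, and then it preserves $\Lambda$ and the intersection form.
It also preserves the Hodge structure, by absolute irreducibility and the
theorem of the fixed part~\cite{De}.

\step{The variable part of the Jacobian.}
The group $\pi$ acts trivially on $\Lambda^*/\Lambda$, where
$\Lambda^*\subset V$ is the dual lattice. So $\Lambda^*/\Lambda$ consists of
torsion sections of the abelian scheme over $\ell\setminus B$ with
homology~$\Lambda$. This scheme has zero trace, and by (a) the order of
$\Lambda^*/\Lambda$ is bounded. We may therefore fix the lattice
$L=V\cap H_1(\mbox{fibre},\ZZ)$, which lies between $\Lambda$ and~$\Lambda^*$.
It defines an abelian subscheme $P$ of the relative Jacobian, with a
polarization of bounded degree. The complementary polarized subvariety $A$ is
constant. The Jacobian is obtained from $A\times P$ by gluing along the
kernels of the two polarizations, both of which are identified with $L^*/L$.

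Let $\cA$ be the moduli space of such polarized varieties $A$, together with
the identification and an auxiliary level structure. Each $a\in\cA$ gives a
principally polarized abelian scheme $J_a$ over $\PP^2\setminus B$, with
fibres $J_{a,t}$. Call $a$ {\it good\/} if $J_a$ is the Jacobian of a generic
fibration with discriminant~$B$. By the Torelli theorem it is enough to bound
the number of good points.

The gluing is a morphism $\cA\times\cA'\to\cA_g$, where $\cA'$ is the
analogous moduli space for the fibres of $P$, without the auxiliary level
structure. For given $g$ only finitely many such morphisms occur. Fix locally
closed projective embeddings of the spaces~$\cA$. For $t\in\ell\setminus B$,
consider the three conditions that $J_{a,t}$ lies in the closure of the
Jacobian locus, lies in the closure of the hyperelliptic locus, or is a
product. Each defines a fibre of a fixed closed subset of $\cA\times\cA'$, so
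each is given by equations of bounded degree in~$a$. Let $Z$ and $Z'$ be the
sets where the first, respectively the second, condition holds for all~$t$.
By B\'ezout's theorem both have bounded degree, and $Z$ contains the good
points. By induction on the dimension it remains to prove the following.

\step{Claim. If $Y\subset Z$ is closed, irreducible and of dimension $l>0$,
then its good points lie in a proper closed subset whose degree is bounded in
terms of $g$ and $\deg Y$.}

\smallskip
We may assume that $Y$ has a good point $a_0$. The family $J_{a,t}$ extends to
a semiabelian scheme over $\cA\times\ell$. For $b\in\ell\cap B$, its fibre at
$(a_0,b)$ is the generalized Jacobian of a curve with one node, which is
irreducible since $\delta\ne0$. This is a non-split extension of an
indecomposable principally polarized variety of dimension $g-1\ge1$
by~$\CC^*$. It is therefore not a limit of products. Since $\ell$ is complete,
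for $a$ in a Zariski neighbourhood $Y_0$ of $a_0$ in $Y$ no $J_{a,t}$ with
$t\in\ell\setminus B$ is a product.

If $a\in Y_0$ and $J_a|_\ell$ is the Jacobian of a curve over $\CC(\ell)$,
then this curve is non-isotrivial and has good reduction outside $\ell\cap B$.
It determines $a$ up to finitely many choices. By (b), {\it for general
$a\in Y$ the variety $J_a|_\ell$ is not a Jacobian over $\CC(\ell)$}. In view
of (c), $Y\not\subset Z'$, and we may ignore the good points in $Y\cap Z'$.

Now (c) provides an \'etale double covering of the open subset of
$Y\times\ell$ where $J_{a,t}$ is the Jacobian of a smooth non-hyperelliptic
curve. Over $\{a\}\times\ell$ it splits for good $a\notin Z'$, but not for
general~$a$. Let $\widetilde Y$ be the normalization of the projective closure
of~$Y$. Let $\Gamma\subset\widetilde Y\times\ell$ be the union of the
components of the branch divisor that dominate~$\widetilde Y$. As $\ell$ is
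simply connected, the degree $h$ of $\Gamma\to\widetilde Y$ is positive. For
general $t$, the fibre $\Gamma_t\subset\widetilde Y$ is reduced and lies over
the union of the hyperelliptic locus, the product locus and the boundary
of~$\cA$. So its degree $\beta$ is bounded in terms of $g$ and $\deg Y$. The
divisor $\Gamma$ is defined by a binary form of degree $h$, whose discriminant
is an effective divisor on $\widetilde Y$ of degree $(2h-2)\beta$.

Let $\tilde a\in\widetilde Y$ lie over a good point outside $Z'$. The covering
is \'etale at a general point of $\{\tilde a\}\times\ell$, which we take as
$t=\infty$. Near $\tilde a$, the divisor $\Gamma$ is then given by a monic
polynomial $\Phi(t)$ with holomorphic coefficients, and the covering is
$y^2=\Phi(t)$. Since it splits at $\tilde a$, the polynomial becomes a square
there. A root of multiplicity $e$ contributes at least $e-1\ge e/2$ to the
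order of the discriminant. So the discriminant lies in the $(h/2)$-th power of
the maximal ideal of~$\tilde a$.

Push the discriminant forward by a finite linear projection
$\widetilde Y\to\PP^l$. We get a hypersurface of degree $(2h-2)\beta$ with
multiplicity $\ge h/2$ at the images of all these points. By (d), the images
lie on a hypersurface of degree $\le4l\beta$. This bound does not involve $h$,
so the Claim and the theorem follow.\qed

\medskip
\noindent{\bf Remarks}

\noindent
$1^\circ$ Inequality (\ref{ineq}) is sharp. For a general projection of a
smooth surface of degree $N$ in $\PP^3$ and $W=\Lambda/2$, we have $\rho=N-1$,
$d=N(N-1)$ and $d^*=N(N-1)^2$, so $\rho(d+d^*)=d^2$.

\smallskip\noindent
$2^\circ$ By restriction to a general plane, Theorems~\ref{main}
and~\ref{vanish} hold with the same constants for morphisms to $\PP^k$ whose
general plane sections are generic.

\smallskip\noindent
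$3^\circ$ The proof gives a doubly exponential $C'(r)$. It gives no explicit
value of $C(g)$, which depends on the constant in~(a). We do not know whether
the exponential growth found in section~1 is the true one.

\end{document}
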